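\documentclass[a4paper,11pt]{amsart}
\usepackage{amsfonts,amssymb,amsmath,amsthm,enumerate}
\usepackage[margin=1in]{geometry}

\newtheorem{prop}{Proposition}[section]
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{thm}[prop]{Theorem}
\newtheorem{cor}[prop]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[prop]{Definition}
\newtheorem{rmk}[prop]{Remark}

\DeclareMathOperator{\spec}{Spec}
\DeclareMathOperator{\sym}{Sym}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\Mat}{Mat}
\newcommand{\ra}{\rightarrow}
\newcommand{\pair}[2]{\langle #1,#2\rangle}
\def\AA{\mathbb A}\def\CC{\mathbb C}\def\FF{\mathbb F}\def\GG{\mathbb G}\def\ZZ{\mathbb Z}
\def\cA{\mathcal A}\def\cK{\mathcal K}\def\cM{\mathcal M}\def\cO{\mathcal O}
\def\cR{\mathcal R}\def\cX{\mathcal X}\def\cY{\mathcal Y}
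\def\fb{\mathfrak b}\def\ff{\mathfrak f}\def\fh{\mathfrak h}\def\ft{\mathfrak t}
\def\dG{\check G}\def\dT{\check T}\def\dg{\check{\mathfrak g}}
\def\GL{\mathrm{GL}}\def\SL{\mathrm{SL}}\def\reg{\mathrm{reg}}

\title{Coulomb branches as non-reductive symplectic quotients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Many Coulomb branches, such as the closure of the minimal nilpotent orbit of $E_8$, have no known construction of ADHM type, that is, as a Hamiltonian reduction of a symplectic vector space. We prove that such a construction always exists if the gauge group is allowed to be non-reductive. For every representation of every connected complex reductive group, the Coulomb branch of Braverman, Finkelberg and Nakajima is the spectrum of the ring of invariants on a central level set of the moment map of a linear symplectic representation, and the mass parameters are realised by moving the level. This applies to slices in affine Grassmannians of type $ADE$ and to the Moore--Tachikawa varieties of $\SL_n$. The main step describes every Coulomb branch as a Whittaker reduction of the cotangent bundle of a degeneration of the Langlands dual group. For quivers whose underlying graph is a tree, we obtain explicit matrix equations.
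\end{abstract}

\maketitle

\section{Introduction}

The ADHM construction \cite{adhm} describes instantons for the classical groups by finitely many matrices, subject to quadratic equations and taken up to a group action. The same pattern produces the classical nilpotent orbits \cite{kp} and quiver varieties \cite{nakajima}: each is a Hamiltonian reduction of a symplectic vector space or, in the language of gauge theory, a Higgs branch. A second supply of symplectic varieties is given by the Coulomb branches $\cM_C(G,N)$, which Braverman, Finkelberg and Nakajima \cite{bfn} attach to a representation $N$ of a reductive group $G$ using convolution on the affine Grassmannian. Three-dimensional mirror symmetry \cite{is} identifies certain Coulomb branches with Higgs branches, and turns their mass parameters into the level of the moment map. However, already in \cite{is} the theories of type $E$ have no such mirror, and it has remained a problem to construct their Coulomb branches as finite dimensional linear quotients. The same problem arises for the varieties of Moore and Tachikawa \cite{mt}.

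Linear quotient constructions are known for tori, where Coulomb branches are hypertoric \cite[\S4]{bfn}, and for many quivers of finite or affine type $A$, through the bow varieties of Nakajima and Takayama \cite{nt}. For $N=0$, the Coulomb branch is the universal centraliser of the Langlands dual group $\dG$ \cite{bfm}, which is a two-sided Whittaker reduction of $T^*\dG$. The descriptions available for general $(G,N)$ are of a different nature. Teleman \cite{teleman} glues two copies of the universal centraliser, and Bielawski and Foscolo \cite{bf} use Weyl group invariant Hilbert schemes of hypertoric varieties. The construction of the Moore--Tachikawa varieties by Ginzburg and Kazhdan (see \cite[\S5]{bfnring}) is a reduction by a non-constant group scheme.

In this paper, we solve the problem for all $(G,N)$ with $G$ connected, by allowing the group that we divide by to be non-reductive. Theorem \ref{main thm} provides a linear symplectic representation of a connected linear algebraic group $H$, with moment map $\mu$, and a central value $\nu$ such that
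\[ \CC[\cM_C(G,N)] \cong \CC[\mu^{-1}(\nu)]^H \]
as Poisson algebras. The right-hand side is the full ring of invariants of the scheme-theoretic level set; no stability condition, normalisation or choice of component is involved. Moreover, $\nu$ depends affine linearly on the masses. In Corollary \ref{cor applications}, we deduce linear quotient constructions of the slices in affine Grassmannians of type $ADE$, of the one-instanton moduli spaces for $E_6$, $E_7$ and $E_8$, and of the Moore--Tachikawa varieties of $\SL_n$.

The main idea is to read the dominant weights of $N$ as cocharacters of $\dG$, and to use them to degenerate $\dG$ inside its Vinberg monoid \cite{vinberg}. This gives a smooth quasi-affine variety $Z$. Theorem \ref{thm comparison} states that $\cM_C(G,N)$ is the affinisation of a reduction of $T^*Z$ by a torus and two maximal unipotent subgroups of $\dG$. Base changes of the Vinberg monoid of this kind were used by Martens and Thaddeus \cite{martens} to compactify reductive groups, and a closely related Whittaker reduction, of the logarithmic cotangent bundle of the wonderful compactification, was studied by B\u{a}libanu \cite{balibanu}. As in \cite{teleman}, we use the masses to separate the weight hyperplanes from the root hyperplanes. We then pass from $T^*Z$ to a vector space. A non-reductive principal bundle makes $Z$ affine, in the spirit of \cite{winkelmann}, and the quadratic equations of the resulting affine variety form the moment map of a linear action of a vector group.

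Let us be clear about the scope of the result. The group $H$ is non-reductive in general, the level is non-zero on the Lie algebra of its unipotent radical, and the stabilisers may have positive dimension. Thus we obtain an algebraic symplectic quotient, and we make no claim about hyperk\"{a}hler metrics. For instantons of charge greater than one, our construction applies to the Coulomb branches which are predicted to be the Uhlenbeck spaces; we do not prove that prediction.

The paper is organised as follows. In Section 2, we show that reductions of cotangent bundles of quasi-affine varieties are reductions of vector spaces. Section 3 recalls what we need about Coulomb branches, constructs $Z$ and describes the level sets of the moment map on $T^*Z$. Section 4 compares the invariants on these level sets with the Coulomb branch, by means of formal arcs, and proves Theorems \ref{thm comparison} and \ref{main thm}. Section 5 contains the applications, and in Section 6 we write down explicit equations for quivers.

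\section{Non-reductive symplectic reductions of vector spaces}

We work over $\CC$. In this section, we fix our notion of reduction and show that a large class of cotangent bundles can be replaced by vector spaces.

\subsection{Reduction at a central value}

Let a linear algebraic group $\Gamma$ act on a smooth variety $Z$. The cotangent lift of this action preserves the Liouville 1-form, and its moment map $\mu_Z : T^*Z \ra (\Lie\Gamma)^*$ evaluates a covector on the vector fields of the action (see \cite[Lemma 2.1]{dh} for linear actions of possibly non-reductive groups). Similarly, a linear symplectic representation $M$ of a linear algebraic group $H$ has a unique homogeneous quadratic moment map $\mu : M \ra \fh^*$. We call $\nu \in \fh^*$ central if it is fixed by $H$. Level sets always carry their scheme structure.

\begin{defn}
The reduction of $M$ by $H$ at a central value $\nu$ is $\spec\CC[\mu^{-1}(\nu)]^H$. The Poisson bracket of two invariants is obtained by lifting them to $\CC[M]$, taking their bracket and restricting it to $\mu^{-1}(\nu)$.
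\end{defn}

\subsection{Cotangent bundles of quasi-affine varieties}

\begin{prop}\label{prop linearise}
Let a connected linear algebraic group $\Gamma$ act on a smooth quasi-affine variety $Z$. Then there are a connected linear algebraic group $H$ with a surjection $H \ra \Gamma$, a linear symplectic action of $H$ on a vector space $T^*V$ with moment map $\mu$, and a central value $\nu_0 \in \fh^*$ with the following property. For every central $\nu \in (\Lie\Gamma)^* \subset \fh^*$, there is a smooth surjective morphism
\[ \mu^{-1}(\nu_0+\nu) \ra \mu_Z^{-1}(\nu), \]
which is compatible with the Liouville forms and induces $\CC[\mu_Z^{-1}(\nu)]^\Gamma \cong \CC[\mu^{-1}(\nu_0+\nu)]^H$.
\end{prop}

\begin{proof}
We first make $Z$ affine. Choose an equivariant open immersion of $Z$ into an affine $\Gamma$-variety $\overline Z$, and a finite dimensional submodule $F \subset \CC[\overline Z]$ whose common zero set is $\overline Z - Z$. Let $\mathrm{ev} : \overline Z \ra F^*$ be the evaluation map. Fix $0 \neq w \in F^*$ and let $P \subset \GL(F^*)$ be its stabiliser, which is connected. Then
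\[ Z' := \{(y,g) \in \overline Z \times \GL(F^*) : gw = \mathrm{ev}(y)\} \]
is affine, and is a $\Gamma$-equivariant principal $P$-bundle over $Z$. Let $Z_1 := Z' \times \GG_m$, with its action of $\Gamma_1 := \Gamma \times P \times \GG_m$. As $Z_1 \ra Z$ is a principal $(P\times\GG_m)$-bundle,
\[ \mu_{Z_1}^{-1}(\nu) = Z_1 \times_Z \mu_Z^{-1}(\nu) \]
is a principal $(P\times\GG_m)$-bundle over $\mu_Z^{-1}(\nu)$, compatibly with the Liouville forms.

Next we define $Z_1$ by quadrics. Let $E \subset \CC[Z']$ be a finite dimensional $(\Gamma\times P)$-submodule which contains $1$ and generates $\CC[Z']$, and let $t$ be the coordinate on $\GG_m$. The graded algebra $B := \bigoplus_{d \geq 0} E^d t^d$ is generated in degree one. Replacing $E$ by a power $E^d$ replaces $B$ by a Veronese subring, so we may assume that $B$ has quadratic relations \cite{ert}. We have $\CC[Z_1] = B[u]/(tu-1)$. Let $V$ be the dual of the $\Gamma_1$-module $Et \oplus \CC u$, and consider the submodule
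\[ Q := \ker\big(\sym^2(Et) \ra B\big) \oplus \CC\, tu \subset \sym^2 V^*. \]
Let $\nu_0 \in Q^*$ vanish on the first summand and take the value $1$ on $tu$. Then $\nu_0$ is $\Gamma_1$-invariant, and the ideal of $Z_1$ in $V$ is generated by the functions $q-\nu_0(q)$ for $q \in Q$.

As functions on $T^*V = V \times V^*$, the elements $q \in Q$ Poisson commute. Their Hamiltonian flows translate the fibre over $v$ by multiples of $dq_v$, and so are linear. Together with the cotangent lift of the $\Gamma_1$-action, they define a linear symplectic action of $H := Q \rtimes \Gamma_1$, where $Q$ is regarded as a vector group. Its moment map has components $q \in Q$ and $\mu_V$. The extension of $\nu_0$ by zero on $\Lie\Gamma_1$ is central, as $\nu_0$ is $\Gamma_1$-invariant.

The level set for $Q$ at $\nu_0$ is $Z_1 \times V^*$. Restriction of covectors makes it a torsor over $T^*Z_1$ under the pullback of the conormal bundle of $Z_1$, and this map is compatible with the Liouville forms and the $\Gamma_1$-moment maps. Hence $\mu^{-1}(\nu_0+\nu)$ is the restriction of this torsor to $\mu_{Z_1}^{-1}(\nu)$. The differentials $dq$ generate the conormal bundle, so the vector fields of $Q$ generate the vertical tangent sheaf of the torsor. Therefore the $Q$-invariant functions on $\mu^{-1}(\nu_0+\nu)$ are the functions on $\mu_{Z_1}^{-1}(\nu)$, and the result follows by taking $\Gamma_1$-invariants.
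\end{proof}

\section{Coulomb branches and degenerations of the dual group}

Let $G$ be a connected reductive group with maximal torus $T$, Weyl group $W$ and a choice of positive roots. Let $\ft = \Lie T$ and let $\ft_\reg$ be the complement of the root hyperplanes. The Langlands dual group $\dG$ has a maximal torus $\dT$, whose cocharacters are the weights of $T$ and whose characters $e^\lambda$ are indexed by the coweights $\lambda$ of $T$. The words root, weight and coweight refer to $G$ unless we say otherwise.

We identify $\dg^*$ with $\dg$ by a non-degenerate invariant form, and so identify $\ft = (\Lie\dT)^*$ with $\Lie\dT$. For a weight $\beta$ and $\xi \in \dg$ with $\ft$-component $x$, we write $\pair{\beta}{\xi} := \beta(x)$.

\subsection{The universal centraliser}

Let $U \subset \dG$ be the maximal unipotent subgroup and $\fb \subset \dg$ the Borel subalgebra given by the positive roots. Let $e_-$ be the sum of non-zero root vectors for the negative simple roots of $\dG$; it defines a central value $\psi \in (\Lie U)^*$. Let $S \subset e_-+\fb$ be the Kostant slice. We recall from \cite{kostant63,kostant78} that $S$ meets each regular adjoint orbit exactly once, that the action map $\dG \times S \ra \dg$ is smooth with image the regular elements, and that $U \times S \ra e_-+\fb$ is an isomorphism. Hence the reduction of $T^*\dG$ by $U \times U$ at $(\psi,-\psi)$ is the universal centraliser
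\[ J := \{(g,\xi) \in \dG \times S : \Ad(g)\xi = \xi\}. \]

Conjugating a pair $(t,x) \in \dT \times \ft_\reg$ into $J$ identifies $(\dT\times\ft_\reg)/W$ with a dense open subset of $J$, and the symplectic form of $J$ pulls back to that of $T^*\dT$. So every $f \in \CC[J]$ has a finite $W$-invariant expansion
\[ f = \sum_\lambda f_\lambda e^\lambda, \qquad f_\lambda \in \CC[\ft_\reg]. \]
The support of $f$ is the set of $\lambda$ with $f_\lambda \neq 0$. If $\xi$ is regular semisimple and $g$ centralises $\xi$, over any extension field of $\CC$, we write $f(g,\xi)$ for the value of this expansion at a pair $(t,x)$ conjugate to $(g,\xi)$.

\subsection{Coulomb branches}

Let $N = N_1 \oplus \dots \oplus N_b$ be a representation of $G$, and let $\ff := \CC^b$ be the space of masses; that is, the Lie algebra of the torus which scales the summands. We list the weights $\chi$ of each summand with multiplicity, and write $m_\chi$ for the coordinate of $m \in \ff$ belonging to that summand. For a coweight $\lambda$, let
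\[ E_\lambda := \prod_\chi (\chi+m_\chi)^{\max(0,-\pair{\chi}{\lambda})} \in \CC[\ft\times\ff], \qquad
d_\lambda := \prod_{\alpha \text{ root}} \alpha^{\max(0,\pair{\alpha}{\lambda})} \in \CC[\ft]. \]
We write $E_{\lambda,m} \in \CC[\ft]$ for the value of $E_\lambda$ at a given $m$. It is non-zero and invariant under the stabiliser $W_\lambda$.

Let $\cA_m$ be the coordinate ring of the fibre $\cM_C(G,N;m)$ over $m$ of the flavour deformation of the Coulomb branch \cite[\S3(viii)]{bfn}; thus $\cM_C(G,N) = \spec\cA_0$. We use only the following known properties, which are part of the abelianisation results in \cite[\S\S4--6]{bfn}. The first is due to Bezrukavnikov, Finkelberg and Mirkovi\'{c} \cite{bfm}; see also \cite{teleman}.

\begin{thm}[\cite{bfm,bfn}]\label{thm bfn}
The algebra $\cA_m$ is a Poisson subalgebra of $\CC[J]$ with the following properties.
\begin{enumerate}[(i)]
\item If $N=0$, it is equal to $\CC[J]$.
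\item It is spanned by elements $M(\lambda,c)$, where $\lambda$ is a dominant coweight and $c \in \CC[\ft]^{W_\lambda}$, which depend linearly on $c$. Every dominant coweight in the support of $M(\lambda,c)$ is $\leq\lambda$, and the coefficient of $e^\lambda$ is $cE_{\lambda,m}/d_\lambda$.
\item Every $f \in \cA_m$ is the value at $m$ of an element $\tilde f \in \CC[J\times\ff]$ such that, for all $\lambda$, the coefficient $\tilde f_\lambda$ is divisible by $E_\lambda$ in $\CC[\ft_\reg\times\ff]$.
\end{enumerate}
\end{thm}

For the reader's convenience, we recall how to read this off from \cite{bfn}. The deformed algebra is the equivariant Borel--Moore homology of a closed subspace $\cR$ of a vector bundle over the affine Grassmannian. It is free over $\CC[\ff]$, and maps to the homology of the affine Grassmannian by intersecting with the zero section. The expansion in the $e^\lambda$ is the expansion in the classes of the $T$-fixed points. The fibre of $\cR$ over the fixed point $\lambda$ is a linear subspace whose normal space has Euler class $E_\lambda$, and the tangent space there to the Schubert cell has Euler class $d_\lambda$. The filtration by Schubert cells then gives (ii). After inverting the roots, the classes of these fibres generate the torus equivariant homology of $\cR$ by the localisation theorem, which gives (iii). Conventions can change the bracket by an overall sign; this is harmless, as we may change the sign of our symplectic forms.

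\subsection{The degeneration attached to a representation}\label{sec Z}

Let $\beta_1,\dots,\beta_r$ be the non-zero dominant weights of $N$, listed with multiplicity, and write $m_j := m_{\beta_j}$. Let $D := \GG_m^r \subset \AA^r$. Viewing each $\beta_j$ as a cocharacter of $\dT$, we define
\[ \beta : D \ra \dT, \qquad \beta(z) := \prod_j \beta_j(z_j). \]

\begin{lemma}\label{lemma Z}
There is a smooth quasi-affine variety $Z$, with an action of $\dG\times\dG\times D$ and a smooth morphism $Z \ra \AA^r$, having the following properties.
\begin{enumerate}[(i)]
\item The preimage of $D$ is $\dG\times D$, with the action $(g_1,g_2,s)\cdot(g,z) = (g_1gg_2^{-1},sz)$.
\item The map $z \mapsto (\beta(z),z)$ extends to a section $\sigma : \AA^r \ra Z$.
\item The group $\dG\times\dG$ acts transitively on every fibre of $Z \ra \AA^r$.
\end{enumerate}
\end{lemma}

\begin{proof}
We use the following facts about the Vinberg monoid \cite{vinberg}; see also \cite[Appendix D]{dg}. It is an affine monoid whose group of units is the quotient of $\dG\times\dT$ by the antidiagonal copy of the centre of $\dG$. The simple roots of $\dG$, evaluated on the factor $\dT$, extend to a morphism from the monoid to an affine space $\AA^l$, and the preimage of $\GG_m^l$ is the group of units. The map $t \mapsto [t^{-1},t]$ extends to a section over $\AA^l$. The $(\dG\times\dG)$-translates of this section form an open subset, the non-degenerate locus, which is smooth over $\AA^l$ and stable under the group of units.

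As the $\beta_j$ are dominant, the simple roots evaluated on $\beta(z)$ define a morphism $\AA^r \ra \AA^l$. Let $Z$ be the pullback of the non-degenerate locus along it, and let $s \in D$ act by scaling $z$ and multiplying by $[1,\beta(s)]$. We identify $\dG\times D$ with the preimage of $D$ by $(g,z) \mapsto ([g^{-1},\beta(z)],z)$, and interchange the two actions of $\dG$ accordingly. Then (i)--(iii) hold.
\end{proof}

From now on, $Z$ denotes any variety with the properties in Lemma \ref{lemma Z}.

\begin{defn}
Let $\Gamma := U\times U\times D$ and $\nu(m) := (\psi,-\psi,m_1,\dots,m_r) \in (\Lie\Gamma)^*$. We define
\[ R_m := \CC[\mu_Z^{-1}(\nu(m))]^\Gamma. \]
\end{defn}

\subsection{The geometry of the level sets}

Write the moment map of $\dG\times\dG$ on $T^*Z$ as $(\xi_L,-\xi_R)$, so that $\xi_L = \Ad(g)\xi_R$ over a point $(g,z) \in \dG\times D$. Let $Y_m \subset T^*Z$ be the level set for $D$ at $(m_1,\dots,m_r)$, which is stable under $\dG\times\dG$, and let
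\[ X_m := \{y \in Y_m : \xi_L(y),\ \xi_R(y) \in S\}. \]
As $U\times S \cong e_-+\fb$, we have $\mu_Z^{-1}(\nu(m)) \cong U\times U\times X_m$, and so $R_m = \CC[X_m]^D$. We write $\cX \subset \cY \subset T^*Z\times\ff$ for the families obtained by letting $m$ vary. In each of these schemes, the boundary is the closed subset $z_1\cdots z_r = 0$. Its complement in $X_m$ is $J\times D$, and its complement in $\cX$ is $J\times D\times\ff$.

A covector at $\sigma(z)$ is determined by its restrictions to the fibre and to the section. By transitivity, the first is given by $(\xi_L,\xi_R)$. We write the second as $\sum_j p_j\,dz_j$. For a root $\gamma$ of $\dG$, let $e_\gamma \in \dg$ be a root vector and, if $\gamma>0$, let $z^\gamma := \prod_j z_j^{\pair{\beta_j}{\gamma}}$.

\begin{lemma}\label{lemma equations}
The restriction of $Y_m$ to the section $\sigma$ is parametrised by
\[ \xi_R = x+\sum_{\gamma>0}(b_\gamma e_\gamma+z^\gamma c_\gamma e_{-\gamma}), \qquad
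\xi_L = x+\sum_{\gamma>0}(z^\gamma b_\gamma e_\gamma+c_\gamma e_{-\gamma}), \]
where the scalars $b_\gamma,c_\gamma$ are arbitrary, and $(x,z,p) \in \ft\times\AA^{2r}$ is subject to the equations
\begin{equation}\label{eq level}
z_jp_j = \beta_j(x)+m_j \qquad (1 \leq j \leq r).
\end{equation}
The same description holds for $\cY$.
\end{lemma}

\begin{proof}
By Lemma \ref{lemma Z} (iii), the map $(\xi_L,\xi_R)$ embeds the relative cotangent bundle along $\sigma$ as a subbundle of the trivial bundle with fibre $\dg\oplus\dg$. Over $D$, this is the graph of $\Ad(\beta(z))$. The displayed formulae also define a subbundle which is this graph over $D$, so the two subbundles agree. For $s \in D$, we have $s\cdot\sigma(z) = (\beta(s)^{-1},1)\cdot\sigma(sz)$. Differentiating shows that the $j$th component of the moment map for $D$ is $z_jp_j-\pair{\beta_j}{\xi_L}$.
\end{proof}

\begin{prop}\label{prop geometry}
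The following statements hold.
\begin{enumerate}[(i)]
\item The schemes $X_m$ and $\cX$ are normal, and their boundaries are nowhere dense. In particular, $R_m$ is a subalgebra of $\CC[J]$.
\item The boundary points at which $\xi_R$ is not regular semisimple form a subset of codimension at least two in $\cX$.
\end{enumerate}
\end{prop}

\begin{proof}
The action map $\dG\times\dG\times\AA^r \ra Z$ given by $\sigma$ is smooth and surjective, and hence so is $\dG\times\dG\times\sigma^*Y_m \ra Y_m$. The action map $\dG\times\dG\times X_m \ra Y_m$ is smooth, being a base change of $(\dG\times S)^2 \ra \dg^2$. The same holds in families, and the closed subsets in the statement are the restrictions of $(\dG\times\dG)$-stable ones. It therefore suffices to prove the corresponding statements for $\sigma^*Y_m$ and $\sigma^*\cY$.

By Lemma \ref{lemma equations}, each of these is the product of an affine space with the scheme $C$ defined by \eqref{eq level}, over the base $\ft$ or $\ft\times\ff$ respectively. The fibres of $C$ over the base are products of $r$ curves. Hence $C$ is a complete intersection, and the preimage of a closed subset of codimension $c$ in the base has codimension at least $c$. The morphism to the base is smooth unless $z_j=p_j=0$ for some $j$. This locus lies over a hyperplane, as $\beta_j \neq 0$, and has fibres of dimension $r-1$; so it has codimension at least two, and $C$ is normal by Serre's criterion. The boundary lies over the hyperplanes $\beta_j+m_j=0$, so it is nowhere dense. This proves (i).

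In $\ft\times\ff$, none of the hyperplanes $\beta_j+m_j=0$ is a root hyperplane. So the boundary points of $C$ with $x \notin \ft_\reg$ have codimension at least two. If $x \in \ft_\reg$, then $\xi_R$ is regular semisimple when all $b_\gamma$ and $c_\gamma$ vanish, and hence when they are general. This proves (ii).
\end{proof}

\section{Comparison of the two rings of functions}

In this section, we prove that the subalgebras $\cA_m$ and $R_m$ of $\CC[J]$ coincide. Both inclusions are tested on formal arcs. We write $\cO = \FF[[\pi]]$ and $\cK = \FF((\pi))$, where $\FF$ is an algebraically closed field containing $\CC$, and we frequently use that $\cO$-points lift along smooth surjective morphisms.

\subsection{Extending functions across the boundary}

\begin{prop}\label{prop inclusion}
We have $\cA_m \subset R_m$.
\end{prop}

\begin{proof}
Let $f \in \cA_m$ and let $\tilde f$ be as in Theorem \ref{thm bfn} (iii). We claim that $\tilde f$ extends from $J\times D\times\ff$ to a regular function on $\cX$. Its restriction to $X_m$ then extends $f$, and is $D$-invariant by Proposition \ref{prop geometry} (i).

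By Proposition \ref{prop geometry}, it suffices to show that $\tilde f$ has no pole along any $\cO$-point of $\cX$ whose generic point is off the boundary and for which $\xi_R$ is regular semisimple modulo $\pi$. Write this generic point as $(g,\xi,z,m')$, where $\xi=\xi_L=\xi_R \in S(\cO)$ and $m' \in \ff(\cO)$. Choose $k \in \dG(\cO)$ such that $x := \Ad(k)\xi$ lies in $\ft_\reg(\cO)$; then $t := kgk^{-1}$ lies in $\dT(\cK)$.

As $(g,z)$ extends to an $\cO$-point of $Z$, we have $g \in \dG(\cO)\beta(z)\dG(\cO)$. By the uniqueness in the Cartan decomposition, after multiplying $k$ by a representative of an element of $W$, we may assume that $t = t_0\beta(z)$ with $t_0 \in \dT(\cO)$. Translating our arc by $(t_0^{-1}k,k)$ gives an $\cO$-point of $\cY$ which lies over $\sigma(z)$ and has $\xi_L=\xi_R=x$. By \eqref{eq level}, we have $\ord(\beta_j(x)+m_j') \geq \ord z_j$ for all $j$. As the $\beta_j$ are among the weights of $N$, it follows that
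\[ \ord E_\lambda(x,m')+\ord e^\lambda(t) \geq \sum_j \big(\max(0,-\pair{\beta_j}{\lambda})+\pair{\beta_j}{\lambda}\big)\ord z_j \geq 0 \]
for every $\lambda$. Since $\tilde f_\lambda$ is divisible by $E_\lambda$ in $\CC[\ft_\reg\times\ff]$, every term of $\tilde f$ takes its value in $\cO$.
\end{proof}

\subsection{Orders of vanishing along hyperplanes}

For the opposite inclusion, we need a supply of arcs in $X_m$.

\begin{lemma}\label{lemma arcs}
Let $z_1,\dots,z_r$ be non-zero elements of $\cO$, and let $k \in \dG(\cO)$. Let $\xi \in \dg(\cO)$ be regular modulo $\pi$ and regular semisimple over $\cK$. Suppose that $g := k\beta(z)$ centralises $\xi$, and that $\pair{\beta_j}{\xi}+m_j \in z_j\cO$ for all $j$. Then $f(g,\xi) \in \cO$ for every $f \in R_m$.
\end{lemma}

\begin{proof}
Both $\xi_R := \xi$ and $\xi_L := \Ad(\beta(z))\xi = \Ad(k^{-1})\xi$ lie in $\dg(\cO)$, and we can solve \eqref{eq level} with $p_j \in \cO$. By Lemma \ref{lemma equations}, these data define an $\cO$-point of $Y_m$ over $\sigma(z)$. Choose $k_0 \in \dG(\cO)$ with $\Ad(k_0)\xi \in S(\cO)$. Translating by $(k_0k,k_0)$ gives an $\cO$-point of $X_m$ whose generic point is $(k_0gk_0^{-1},\Ad(k_0)\xi,z)$.
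\end{proof}

We write $\ord_\Pi$ for the order of vanishing of a rational function on $\ft$ along an affine hyperplane $\Pi$.

\begin{prop}\label{prop orders}
Let $\Pi \subset \ft$ be an affine hyperplane. Let $I$ be a non-empty set of indices such that the weights $\beta_j$, for $j \in I$, lie on a common ray and the functions $\beta_j+m_j$ vanish on $\Pi$, and put $\delta := \sum_{j\in I}\beta_j$. Let $f \in R_m$, let $\lambda$ be maximal among the dominant coweights in the support of $f$, and let $\eta \in W\lambda$ satisfy $\pair{\delta}{\eta}<0$.
\begin{enumerate}[(i)]
\item If $\Pi$ is not a root hyperplane, then $\ord_\Pi f_\eta \geq -\pair{\delta}{\eta}$.
\item If $\Pi=\ker\alpha$, where $\alpha$ is the root on the ray of $\delta$, then $\ord_\Pi f_\eta \geq \pair{\alpha-\delta}{\eta}$.
\end{enumerate}
\end{prop}

\begin{proof}
We apply Lemma \ref{lemma arcs} with $z_j=y$ for $j \in I$ and $z_j=1$ otherwise, for various non-zero $y \in \cO$; then $\beta(z)=\delta(y)$. Below, $\zeta$, $t$ and $s$ are $\FF$-points of $\Pi$, of a subtorus of $\dT$ and of $\GG_m$ respectively, which are generic and independent over $\CC$.

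For (i), let $t$ be generic in $\dT$ and choose $x_0 \in \ft$ with $\delta(x_0) \neq 0$. Take $y=\pi$, $k=t$ and $\xi=\zeta+\pi x_0$. As $\zeta$ is regular, the lemma gives
\[ \sum_\kappa f_\kappa(\zeta+\pi x_0)\,e^\kappa(t)\,\pi^{\pair{\delta}{\kappa}} \in \cO. \]
The elements $e^\kappa(t)$ are linearly independent over $\CC(\zeta)$, so each term lies in $\cO$. This proves (i).

For (ii), we have $m_j=0$ for $j \in I$, and $\delta=n\alpha/2$ for the positive integer $n := \pair{\delta}{\alpha^\vee}$. Let $\phi : \SL_2 \ra \dG$ be the root homomorphism with $\phi(\diag(v,v^{-1}))=\alpha(v)$, and let $x_\alpha := d\phi(\diag(1,-1)) \in \ft$, which does not lie in $\Pi$. Let $t$ be generic in the identity component $\dT_\alpha$ of the kernel of $e^{\alpha^\vee}$. Both $t$ and $\zeta$ are centralised by the image of $\phi$.

Suppose that $y,a,h \in \pi\cO$ satisfy $yh \neq 0$, $a \in y\cO$ and $h^2-a^2=y^n$. Consider
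\[ A := \begin{pmatrix} a & 1 \\ y^n & -a \end{pmatrix}, \qquad
L := \begin{pmatrix} 0 & 1 \\ 1 & -2a \end{pmatrix}, \qquad
\xi := \zeta+d\phi(A), \qquad k := t\,\phi(iL), \]
where $i=\sqrt{-1}$, so that $\det(iL)=1$. Modulo $\pi$, the matrix $A$ is a non-zero nilpotent, so $\xi$ is regular. The eigenvalues of $A$ are $\pm h$, so $\xi$ is regular semisimple over $\cK$. For $j \in I$, we have $\pair{\beta_j}{\xi}=a\beta_j(x_\alpha) \in y\cO$. If $v^2=y$, then $\delta(y)=\alpha(v^n)$ and, as $L\diag(y^n,1)=A-a$, we find
\[ g = k\,\delta(y) = t\,\phi\big(iv^{-n}(A-a)\big). \]
Thus $g$ centralises $\xi$, and Lemma \ref{lemma arcs} applies. Diagonalising $A$ and using $v^{-n}(h-a)=v^n/(h+a)$, we obtain
\begin{equation}\label{eq rank one}
f\Big(t\,\delta(y)\,\alpha\Big(\frac{i}{h+a}\Big),\ \zeta+hx_\alpha\Big) \in \cO.
\end{equation}

First suppose that $n \geq 2$. Take $y=\pi$, $h+a=s\pi$ and $h-a=s^{-1}\pi^{n-1}$. Then $h$ has order one, with leading coefficient $\bar h=s/2$ if $n \geq 3$ and $\bar h=(s+s^{-1})/2$ if $n=2$. For $\kappa$ in the support of $f$, let $o_\kappa := \ord_\Pi f_\kappa$ and $l_\kappa := \pair{\alpha}{\kappa}$. The term of \eqref{eq rank one} indexed by $\kappa$ has order
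\[ o_\kappa+\pair{\delta-\alpha}{\kappa} = o_\kappa+(n/2-1)l_\kappa, \]
and its leading coefficient is a non-zero element of $\CC(\zeta)$ times $e^\kappa(t)\,\bar h^{o_\kappa}s^{-l_\kappa}$. We claim that the leading coefficients of the terms of a given order $o$ are linearly independent over $\CC(\zeta)$. Indeed, $\kappa$ is determined by $e^\kappa(t)$ and $l_\kappa$, and $\bar h^{o_\kappa}s^{-l_\kappa}$ is a non-zero constant times $s^{o-nl_\kappa/2}$ if $n \geq 3$, and equals $\bar h^{o}s^{-l_\kappa}$ if $n=2$. Hence the terms of lowest order do not cancel, and so every term has non-negative order. For $\kappa=\eta$, this is the required inequality.

Now suppose that $n=1$, so that $\alpha=2\delta$. Put $w := (1+s\pi)/(1-s\pi)$. We claim that
\begin{equation}\label{eq two arcs}
f\big(t\,\delta(\pm w),\ \zeta+\pi x_\alpha\big) \in \cO.
\end{equation}
For the minus sign, this is \eqref{eq rank one} with $h=\pi$, $a=-s\pi^2$ and $y=h^2-a^2$, since $-y/(h+a)^2=-w$. For the plus sign, apply Lemma \ref{lemma arcs} with all $z_j=1$ and
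\[ A_0 := \begin{pmatrix} 0 & 1 \\ \pi^2 & 0 \end{pmatrix}, \qquad \xi=\zeta+d\phi(A_0), \qquad
k=t\,\phi\big((1-s^2\pi^2)^{-1/2}(1+sA_0)\big). \]

As $\pair{\delta}{\alpha^\vee}=1$, the coweights with the same restriction to $\dT_\alpha$ as $\eta$ are those in $\eta+\ZZ\alpha^\vee$. Since $t$ is generic, \eqref{eq two arcs} shows that the Laurent polynomial
\[ F(u) := \sum_{\kappa\in\eta+\ZZ\alpha^\vee} f_\kappa(\zeta+\pi x_\alpha)\,u^{\pair{\delta}{\kappa}} \in \CC(\zeta)((\pi))[u^{\pm1}] \]
satisfies $F(\pm w) \in \cO$. Let $d := -\pair{\delta}{\eta}$. All exponents of $F$ lie in $[-d,d]$. Otherwise $\eta$ would lie strictly between some $\kappa$ in the support and its reflection $s_\alpha\kappa$, and the dominant conjugate of $\kappa$ would be strictly greater than $\lambda$.

Let $\pi^{-o}F_0(u)$ be the term of $F$ of lowest order in $\pi$, and suppose that $o>0$. Expand $F=\sum c_{pq}\pi^p(u\mp1)^q$ around $u=\pm1$. As $w=1+2s\pi+\cdots$ and $s$ is transcendental over $\CC(\zeta)$, the order of $F(\pm w)$ is the least value of $p+q$ with $c_{pq} \neq 0$. Therefore $F_0$ vanishes to order at least $o$ at both $1$ and $-1$, which forces $2o \leq 2d$. Hence in all cases $\ord_\Pi f_\eta \geq -d=\pair{\alpha-\delta}{\eta}$.
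\end{proof}

\subsection{The Coulomb branch as a reduction}

\begin{thm}\label{thm comparison}
Let $N$ be a representation of a connected reductive group $G$, and let $Z$ be as in Lemma \ref{lemma Z}. For every $m \in \ff$, we have
\[ \CC[\cM_C(G,N;m)] = \CC[\mu_Z^{-1}(\nu(m))]^{U\times U\times D} \]
as subalgebras of $\CC[J]$.
\end{thm}

\begin{proof}
By Proposition \ref{prop inclusion}, it remains to show that every non-zero $f \in R_m$ lies in $\cA_m$. We use induction on the number of dominant coweights which are $\leq$ some dominant coweight in the support of $f$; this number is finite. Let $\lambda$ be maximal among them. By Theorem \ref{thm bfn} (i) and (ii) for the zero representation, we have $f_\lambda=c/d_\lambda$ with $c \in \CC[\ft]^{W_\lambda}$.

We claim that $E_{\lambda,m}$ divides $c$. Let $\Pi$ be a hyperplane on which $E_{\lambda,m}$ vanishes. The weights $\chi$ such that $\pair{\chi}{\lambda}<0$ and $\chi+m_\chi$ vanishes on $\Pi$ lie on a common ray. If $\delta$ is their sum, then $\ord_\Pi E_{\lambda,m}=-\pair{\delta}{\lambda}$. Choose $w \in W$ which makes this ray dominant. It carries these weights, with their masses, to a subfamily $(\beta_j)_{j\in I}$. We apply Proposition \ref{prop orders} to $w\Pi$, $I$ and $\eta=w\lambda$, and use the $W$-invariance of $f$.

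If $\Pi$ is not a root hyperplane, then $\ord_\Pi d_\lambda=0$ and $\ord_\Pi f_\lambda \geq -\pair{\delta}{\lambda}$. If $\Pi=\ker\alpha$, with $\alpha$ on the ray of $\delta$, then $\ord_\Pi d_\lambda=-\pair{\alpha}{\lambda}$ and $\ord_\Pi f_\lambda \geq \pair{\alpha-\delta}{\lambda}$. In both cases $\ord_\Pi c \geq -\pair{\delta}{\lambda}$, which proves the claim.

Thus $c/E_{\lambda,m} \in \CC[\ft]^{W_\lambda}$. The difference $f-M(\lambda,c/E_{\lambda,m})$ lies in $R_m$ by Proposition \ref{prop inclusion}, and its coefficient of $e^\lambda$ is zero. By Theorem \ref{thm bfn} (ii), it is either zero or covered by the inductive hypothesis. Hence $f \in \cA_m$.
\end{proof}

We can now prove the main result.

\begin{thm}\label{main thm}
Let $N$ be a representation of a connected reductive group $G$. There are a connected linear algebraic group $H$, a finite dimensional linear symplectic representation of $H$ with moment map $\mu$, and an affine linear map $m \mapsto \nu_m$ from $\ff$ to the central values in $\fh^*$, such that
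\[ \cM_C(G,N;m) \cong \spec\CC[\mu^{-1}(\nu_m)]^H \]
as Poisson varieties for every $m \in \ff$. In particular, $\cM_C(G,N)$ is a Hamiltonian reduction of a symplectic vector space.
\end{thm}

\begin{proof}
Apply Proposition \ref{prop linearise} to the action of $\Gamma=U\times U\times D$ on $Z$, and put $\nu_m := \nu_0+\nu(m)$. Together with Theorem \ref{thm comparison}, this gives the isomorphism of algebras.

It remains to compare the brackets. The level set $\mu^{-1}(\nu_m)$ is smooth over $X_m$. Hence it is reduced, and the preimage $C$ of $J\times D$ is a smooth dense open subset. It is coisotropic, as $\nu_m$ is central. The projection $q : C \ra J$ is smooth and surjective. By the compatibility with Liouville forms and the description of $J$ as a reduction of $T^*\dG$, the ambient symplectic form restricts on $C$ to the pullback of that of $J$. So, if a polynomial restricts to $q^*f$ on $C$, then its Hamiltonian vector field is tangent to $C$ and projects to the Hamiltonian vector field of $f$. Therefore the bracket on the invariants is the restriction of the bracket of $\CC[J]$, as is the bracket on $\cA_m$.
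\end{proof}

\section{Geometric applications}

Several varieties from representation theory and gauge theory are known to be Coulomb branches, and so Theorem \ref{main thm} gives each of them a construction of ADHM type.

\begin{cor}\label{cor applications}
Each of the following affine varieties is isomorphic to the reduction of a symplectic vector space by a connected linear algebraic group at a central value.
\begin{enumerate}[(i)]
\item The generalised transversal slices $\overline{\mathcal W}{}^\lambda_\eta$ in the affine Grassmannian of an adjoint group of type $A$, $D$ or $E$.
\item The closures of the minimal nilpotent orbits of $E_6$, $E_7$ and $E_8$; that is, the centred one-instanton moduli spaces for these groups.
\item The Moore--Tachikawa varieties of $\SL_n$ attached to a sphere with at least three punctures.
\end{enumerate}
\end{cor}

\begin{proof}
The varieties in (i) are the Coulomb branches of the framed quiver gauge theories of the corresponding Dynkin type \cite[Theorem 3.10]{bfnquiver}. For the highest coroot $\theta$, the slice $\overline{\mathcal W}{}^\theta_0$ is the closure of the minimal nilpotent orbit \cite{mov}, which gives (ii). The varieties in (iii), as defined by Ginzburg and Kazhdan, are the Coulomb branches of star-shaped quivers, with gauge group a product of general linear groups modulo scalars \cite[\S5]{bfnring}.
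\end{proof}

\begin{rmk}
Consider an affine quiver of type $E$, with dimension vector $k$ times the minimal imaginary root and a one dimensional framing at the affine node. Its Coulomb branch is predicted to be the Uhlenbeck space of instantons of charge $k$ on $\mathbb R^4$ for the corresponding exceptional group \cite{is,cfhm}. Theorem \ref{main thm} applies to these Coulomb branches for every $k$. As the quivers are trees, so do the explicit equations of the next section.
\end{rmk}

\section{Examples}

The representation produced by Proposition \ref{prop linearise} is large. In this section, we show that for many quivers one can avoid most of it, at the price of using a polynomial action instead of a linear one.

\subsection{Quivers whose underlying graph is a tree}

Let $G=\prod_{i\in I}\GL_{n_i}$, let $\Omega$ be a finite family of non-empty subsets of $I$, and let
\[ N=\bigoplus_{e\in\Omega}\ \bigotimes_{i\in e}\CC^{n_i}. \]
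This includes every framed quiver whose underlying graph is bipartite, and in particular every tree, with the edges as subsets of size two and the framings as subsets of size one. Indeed, we can orient all edges from one class of vertices to the other and apply the inverse transpose automorphism at the sources. The Coulomb branch does not change when a summand of $N$ is replaced by its dual \cite[\S6(viii)]{bfn}.

Consider the symplectic variety
\[ M := T^*\Big(\prod_{i\in I}(\Mat_{n_i}\times\GG_m)\times\AA^\Omega\Big), \]
with coordinates in which the Liouville form is $\sum_i\big(\mathrm{tr}(B_i\,dA_i)+v_i\,du_i/u_i\big)+\sum_e p_e\,dz_e$. Write $z_{(i)} := \prod_{e\ni i}z_e$. The group $\dG\times\dG$ acts on the base by
\[ A_i \mapsto g_iA_i(g_i')^{-1}, \qquad u_i \mapsto u_i\det g_i/\det g_i', \]
and $D=\GG_m^\Omega$ acts by $z_e \mapsto s_ez_e$ and $u_i \mapsto u_i/s_{(i)}$. The Hamiltonian flows of the functions $\det A_i-u_iz_{(i)}$ give an action of $\GG_a^I$ on $M$ which commutes with $\Gamma=U\times U\times D$. We say that a matrix is Hessenberg if its entries are $1$ on the subdiagonal and $0$ below it.

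\begin{prop}\label{prop trees}
The Coulomb branch $\cM_C(G,N;m)$ is the spectrum of the ring of $(\GG_a^I\times\Gamma)$-invariants on the closed subscheme of $M$ defined by
\[ A_iB_i \text{ and } B_iA_i \text{ are Hessenberg}, \qquad \det A_i=u_i\prod_{e\ni i}z_e, \qquad z_ep_e=m_e+\sum_{i\in e}v_i, \]
for all $i \in I$ and $e \in \Omega$.
\end{prop}

\begin{proof}
Each summand of $N$ has a unique dominant weight, and the $i$th component of $\beta(z)$ is $\diag(z_{(i)},1,\dots,1)$. Let
\[ Z := \{(A,u,z) : \det A_i=u_iz_{(i)} \text{ and } \operatorname{rank}A_i \geq n_i-1 \text{ for all } i\}. \]
The differential of the determinant at $A_i$ is given by $\adj(A_i) \neq 0$, so $Z$ is smooth over $\AA^\Omega$. It has the section $A=\beta(z)$, $u=1$. Its fibres are products of copies of $\GL_{n_i}$ and of $\{\operatorname{rank}A_i=n_i-1\}\times\GG_m$, on which $\dG\times\dG$ acts transitively. So $Z$ has the properties in Lemma \ref{lemma Z}.

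On $M$, the components of $\xi_L$ and $\xi_R$ are $A_iB_i+v_i$ and $B_iA_i+v_i$. Hence the displayed equations define the level set for $\GG_a^I\times\Gamma$ at $(0,\nu(m))$. A Hessenberg matrix of size $n$ has rank at least $n-1$, so this level set lies over $Z$. The differentials of the functions $\det A_i-u_iz_{(i)}$ form a basis of the conormal bundle of $Z$. Therefore the level set is a $\GG_a^I$-torsor over $\mu_Z^{-1}(\nu(m))$, and we conclude by Theorem \ref{thm comparison}.
\end{proof}

\subsection{The minimal nilpotent orbit of $E_8$}

Take the Dynkin quiver of type $E_8$, with dimensions $2,3,4,5,6,4,2$ along the long row and $3$ at the remaining vertex, and with a one dimensional framing at the first vertex. Its Coulomb branch is the closure of the minimal nilpotent orbit, as in the proof of Corollary \ref{cor applications}. Here $|I|=|\Omega|=8$, $\sum n_i=29$ and $\sum n_i^2=119$. Proposition \ref{prop trees} presents this orbit closure as a reduction of the $270$ dimensional variety $T^*(\AA^{127}\times\GG_m^8)$ by a connected solvable group of dimension $8+90+8=106$. This agrees with the dimension $270-2\cdot106=58$ of the orbit.

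\end{document}
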